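# Modular Hamiltonian for massive fields in de Sitter and Minkowski diamonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We diagonalize the modular Hamiltonian of a free scalar field of arbitrary positive mass for diamonds of arbitrary size, in de Sitter and Minkowski spacetime of any dimension $d\ge3$. In each partial wave the one-particle spectrum is simple and purely absolutely continuous. In de Sitter spacetime the normalized eigenmodes are convergent series of static-patch modes with complex frequencies, and they are determined by a solution of the Painlevé VI equation. In Minkowski spacetime they are given by a Fredholm equation with an explicit kernel and are governed by Painlevé V. We obtain from them the modular flow, the modular conjugation and the relative entropy of coherent states.

## 1 Introduction

The entanglement entropy of a region diverges in quantum field theory, whereas the relative entropy of two states has a meaning without a cutoff. Its definition uses Tomita–Takesaki theory [1]. For a von Neumann algebra $\mathfrak A$ with a cyclic and separating vector $\Omega$, the closure of the map $X\Omega\mapsto X^\dagger\Omega$, $X\in\mathfrak A$, has a polar decomposition $J\Delta^{1/2}$. Here $J$ is the modular conjugation, and the modular Hamiltonian $\ln\Delta$ generates a flow $X\mapsto\Delta^{i\tau}X\Delta^{-i\tau}$ on $\mathfrak A$. For unitary $X\in\mathfrak A$, Araki's relative entropy [2] of $X\Omega$ with respect to $\Omega$ is
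$$\mathcal S=-(X\Omega,\ln\Delta\,X\Omega).\tag{1.1}$$

To evaluate (1.1) one needs the spectral decomposition of $\Delta$. The results closest to the present work are the following.

- For Minkowski wedges [3] and the de Sitter static patch [4,5], the flow is an isometry for every mass.
- For conformal fields in diamonds it is a conformal transformation. This is due to Hislop and Longo [6] in Minkowski spacetime and to Fröb [7] in de Sitter spacetime, where it was applied to relative entropy in [8]. Casini and Saba [9] treated the Maxwell field in $d\neq4$, whose partial waves are those of a massless scalar.
- For massive fields in diamonds there are abstract operator formulas [10], numerical approximations [11], a small-mass expansion for fermions in $d=2$ [12], and bounds [13].
- For the massive scalar in an interval of *two-dimensional Minkowski* spacetime, Arias and Fondevila [14] recently constructed the modular eigenvectors and outlined a proof of their completeness. Their solution involves the Painlevé V transcendent of [15,16]. Painlevé VI is known to describe interval entropies in two-dimensional anti-de Sitter spacetime [17].

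To our knowledge, no exact diagonalization was known for a massive field in a Minkowski diamond with $d>2$, or for a scalar of general mass in a finite de Sitter diamond. We give one in both cases, for all $d\ge3$. For each spherical harmonic $Y$ and each $s\in\mathbb R$ we construct a solution $\Phi_s$ of the Klein–Gordon equation in the diamond. We prove that these modes are complete and orthonormal, and that
$$\big(\Omega,\phi(x)\Delta^{i\tau}\phi(x')\Omega\big)=\sum_Y\int e^{-2\pi is\tau}\,\Phi_s(x)\overline{\Phi_s(x')}\,ds.\tag{1.2}$$
For the free field, this extends the de Sitter result of [7] from the conformal mass to all positive masses.

The starting point is that a partial wave in the diamond is described by test functions on a time interval, a form of the timelike tube theorem [18]. The modular problem then concerns a weighted space of entire functions in the sense of de Branges [19]. We borrow the form of the reproducing kernels from the theory of integrable operators [20], and the passage from residue conditions to a Lax pair from Borodin [21].

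Section 2 gives the diagonalization in Minkowski spacetime, by an argument that uses only two properties of the two-point function. Section 3 applies it to de Sitter spacetime and derives the mode series and the Painlevé equations. We conclude in section 4, and appendices A–C contain the longer computations. We write $\langle\omega\rangle=(1+|\omega|^2)^{1/2}$ and $h^*(\omega)=\overline{h(\bar\omega)}$. Powers have their principal values, integrals over frequencies run over $\mathbb R$, and $\lesssim$ means inequality up to a constant factor.

## 2 Minkowski spacetime

We first express the modular operator of a partial wave through a weight on the frequency axis. We then construct its generalized eigenfunctions, and obtain their normalization and completeness from the resolvent.

### 2.1 Free real scalar field

Let $\phi$ be the field of mass $m>0$ and $\Omega$ its vacuum. The algebra $\mathfrak A$ is generated by the $e^{i\phi(f)}$ with real $f$ supported in the diamond
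$$D=\{|t|+r<L\}.$$
By the Reeh–Schlieder theorem, $\Omega$ is cyclic and separating. The operators $\Delta$ and $J$ are the second quantizations of one-particle operators $\delta$ and $j$, where $j\delta^{1/2}$ is the closure of $\phi(f)\Omega\mapsto\phi(\bar f)\Omega$ [22].

Let $Y$ run over a real orthonormal basis of spherical harmonics. For $Y$ of degree $\ell$ set
$$\nu=\ell+\frac{d-3}{2}\ge0,\qquad a=\nu+\frac12.$$
The mode functions
$$U_\omega=e^{-i\omega t}\,r^{1-d/2}\,\psi_\omega(r)\,Y,\qquad\psi_\omega(r)=\sqrt{r/2}\;k^{-\nu}J_\nu(kr),\qquad k^2=\omega^2-m^2,$$
are entire in $\omega$. With $F(\omega)=\int fU_{-\omega}\,d\mathrm{vol}$, the partial-wave expansion of the two-point function reads
$$\|\phi(f)\Omega\|^2=\sum_Y\int|F(\omega)|^2\,W(\omega)\,d\omega,\tag{2.1}$$
where $W(\omega)=\Theta(\omega-m)(\omega^2-m^2)^\nu$. Different harmonics decouple, and we fix one of them.

Let $\mathcal E$ be the space of entire functions with $|h(\omega)|\lesssim\langle\omega\rangle^Ne^{L|\operatorname{Im}\omega|}$ for some $N$. These are the Fourier transforms of distributions supported in $[-L,L]$. Let $\mathcal P\subset\mathcal E$ consist of the transforms of $C_c^\infty(-L,L)$. Dilating and mollifying shows that $\mathcal P$ is dense in $\mathcal E\cap L^2(\langle\omega\rangle^\sigma d\omega)$ for every $\sigma$.

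As $f$ ranges over $C_c^\infty(D)$, the function $F$ ranges exactly over $\mathcal P$. Indeed, Green's identity gives $F=F_1+\omega F_0$ with $F_i=\int_0^\infty\psi_\omega f_i\,dr$. Up to constants, the $f_i$ are the radial Cauchy data at $t=0$ of the solution generated by $f$. They are arbitrary functions of the form $r^a$ times an even element of $C_c^\infty(-L,L)$. By the Paley–Wiener theorem for radial functions on $\mathbb R^{2\nu+2}$, the $F_i$ are arbitrary even elements of $\mathcal P$ in the variable $k$, and hence also in $\omega$. Finally, the odd elements of $\mathcal P$ are $\omega$ times the even ones.

Replacing $f$ by $\bar f$ replaces $F(\omega)$ by $F^*(-\omega)$. The one-particle space $\mathcal H$ of the partial wave is therefore the closure of $\mathcal P$ in $L^2(Wd\omega)$, and $\mathcal P$ is a core for $\delta^{1/2}$, with
$$\|\delta^{1/2}F\|^2=\int|F(\omega)|^2\,W(-\omega)\,d\omega.\tag{2.2}$$
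Define
$$v_s(\omega)=e^{-\pi s}W(\omega)-e^{\pi s}W(-\omega).$$
In the rest of this section we use only the following properties of the weight $W\ge0$.

- **(W1)** $|W(\omega)-\Theta(\omega)\omega^{2\nu}|\lesssim\langle\omega\rangle^{2\nu-2}$.
- **(W2)** For each real $s$ there is a real $\omega_s$ such that $(\omega-\omega_s)v_s(\omega)\ge0$ for all $\omega$.

The Minkowski weight has both, with $\omega_s=0$.

Let $\mathcal X$ be the domain of $\delta^{1/2}$ with its graph scalar product
$$(F,G)_\rho=\int\bar FG\rho\,d\omega,\qquad\rho(\omega)=W(\omega)+W(-\omega).$$
By (W1), $\rho$ is comparable to $\langle\omega\rangle^{2\nu}$ outside a bounded interval. Restriction to that interval is a compact operator on $\mathcal E\cap L^2(\langle\omega\rangle^{2\nu}d\omega)$, and the $\rho$-norm of a non-zero entire function is non-zero. The two norms are thus equivalent, and $\mathcal X=\mathcal E\cap L^2(\langle\omega\rangle^{2\nu}d\omega)$. In particular, for real $\zeta$ there are uniformly bounded vectors $k_\zeta\in\mathcal X$ with $F(\zeta)=(k_\zeta,F)_\rho$.

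The operator $B=(1-\delta)(1+\delta)^{-1}$ is bounded and self-adjoint on $\mathcal X$, and $\pm1$ are not eigenvalues. By (2.1) and (2.2),
$$\big(G,(B-\tanh\pi s)F\big)_\rho=\frac1{\cosh\pi s}\int\bar GF\,v_s\,d\omega.\tag{2.3}$$
The spectral value $\tanh\pi s$ of $B$ corresponds to $\delta=e^{-2\pi s}$.

### 2.2 Modular eigenfunctions

In view of (2.3), for real $s$ we look for generalized eigenfunctions in
$$\mathcal N_s=\Big\{h\in\mathcal E:\ \int Gh\,v_s\,d\omega=0\ \text{ for all }G\in\mathcal P\Big\}.$$
Put
$$e_\pm(\omega)=e^{\pm i\omega L}(\pm i\omega)^{-a\mp is}.$$
We write $h_1\simeq h_2$ if $h_1-h_2=O(|\omega|^{-a-1}\ln|\omega|)$ as $\omega\to\pm\infty$. The following uniqueness statement will be used repeatedly.

**(U)** *Let $h\in\mathcal N_s$ and $h\simeq c_+e_++c_-e_-$. If any one of $c_+$, $c_-$, $h(\omega_s)$ vanishes, then $h=0$.*

To prove it, note that $|hv_s|\lesssim\langle\omega\rangle^{a-1}$. By density, the relation defining $\mathcal N_s$ therefore holds for all $G\in\mathcal E$ with $\langle\omega\rangle^aG\in L^2$.

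If $h(\omega_s)=0$, take $G=h^*/(\omega-\omega_s)$. Then $\int|h|^2v_s/(\omega-\omega_s)\,d\omega=0$, and $h=0$ by (W1) and (W2). The functions considered in (U) thus form a space of dimension at most one.

This space is invariant under $h\mapsto h^*$, which sends $(c_+,c_-)$ to $(\bar c_-,\bar c_+)$. Hence $|c_+|=|c_-|$. If both vanish, then $\langle\omega\rangle^ah\in L^2$, and we can approximate $h^*$ in this norm by $G_n\in\mathcal P$. Testing with $(\omega-\omega_s)G_n$ gives $\int|h|^2(\omega-\omega_s)v_s\,d\omega=0$, so again $h=0$.

For existence we compare with the massless weight $\Theta(\omega)\omega^{2\nu}$. Let $v_s^0$ be the corresponding $v_s$, and put $w_s=v_s-v_s^0$. For $0\le\operatorname{Im}s\le\frac14$ define
$$\mathcal F_b(\omega)=(2L)^b\frac{\Gamma(2a-b)}{\Gamma(2a)}\,e^{i\omega L}\,{}_1F_1(b;2a;-2i\omega L),$$
$$V^0(\omega)=\mathcal F_{a+is}(\omega),\qquad\tilde V^0(\omega)=\mathcal F_{a-1-is}(-\omega),$$
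$$K^0(\omega,\zeta)=\frac{V^0(\omega)\tilde V^0(\zeta)-\tilde V^0(\omega)V^0(\zeta)}{2\pi(\omega-\zeta)},\qquad(Ah)(\omega)=\int K^0(\omega,\zeta)h(\zeta)w_s(\zeta)\,d\zeta.\tag{2.4}$$
The operator $A$ acts on the Banach space $\mathcal B$ of continuous functions with finite norm $\sup_{\mathbb R}\langle\omega\rangle^{a-1}|h|$. Appendix A proves three facts.

- **(A1)** For $G\in\mathcal P$ we have $\int GV^0v_s^0\,d\omega=\int G\tilde V^0v_s^0\,d\omega=0$ and $\int GK^0(\cdot,\zeta)v_s^0\,d\omega=G(\zeta)$.
- **(A2)** $A$ is compact and norm-continuous in $(s,L)$. Both $Ah$ and $K^0(\cdot,\zeta)$ lie in $\mathcal E$ and are $O(|\omega|^{-a-\operatorname{Im}s})$.
- **(A3)** For real $s$, with $c^0=(2L)^{2is}\,\Gamma(a-is)/\Gamma(a+is)$,
$$V^0\simeq e_++c^0e_-,\qquad K^0(\cdot,\zeta)\simeq\frac{i}{2\pi}V^0(\zeta)\,e_-,\qquad Ah\simeq\frac i{2\pi}\Big(\int V^0hw_s\,d\zeta\Big)e_-.$$

By (A1), for $h\in\mathcal B$ and $G\in\mathcal P$,
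$$\int Gh\,v_s\,d\omega=\int G\,(h+Ah)\,v_s^0\,d\omega.\tag{2.5}$$
For real $s$, a solution of $h+Ah=0$ therefore lies in $\mathcal N_s$. It has $c_+=0$ by (A3), so it vanishes by (U). By the Fredholm alternative, $1+A$ is invertible for every real $s$ and every $L>0$, and we define
$$V_s=(1+A)^{-1}V^0.\tag{2.6}$$

Equation (2.5), (A3) and (U) show that $V_s$ is the unique element of $\mathcal N_s$ with $V_s\simeq e_++\text{const}\cdot e_-$. The constant is a phase,
$$V_s\simeq e_++e^{i\vartheta}e_-,\qquad e^{i\vartheta}=c^0-\frac i{2\pi}\int V^0V_s\,w_s\,d\omega.\tag{2.7}$$
Uniqueness and $v_{-s}(-\omega)=-v_s(\omega)$ also give
$$V_s^*=e^{-i\vartheta}V_s,\qquad V_s(-\omega)=V_{-s}^*(\omega),\qquad V_s(\omega_s)\ne0.\tag{2.8}$$

Moreover, all zeros of $V_s$ are real and simple. For a non-real or multiple zero $\zeta$ we could test with $G=(\omega-\omega_s)V_s^*/[(\omega-\zeta)(\omega-\bar\zeta)]$, and the integral would be strictly positive.

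### 2.3 Modular data for double cones

By (A2), $1+A$ remains invertible for $s$ slightly above the real axis. Set $K_s(\cdot,\zeta)=(1+A)^{-1}K^0(\cdot,\zeta)$, which is continuous in $s$ down to the real axis. By (2.5) and (A1),
$$\int G(\omega)K_s(\omega,\zeta)\,v_s(\omega)\,d\omega=G(\zeta)\qquad(G\in\mathcal P).\tag{2.9}$$
For $\operatorname{Im}s>0$, (A2) shows that $K_s(\cdot,\zeta)\in\mathcal X$. Comparison with (2.3) then identifies the resolvent:
$$\big(k_\omega,(B-\tanh\pi s)^{-1}k_\zeta\big)_\rho=\cosh(\pi s)\,K_s(\omega,\zeta).\tag{2.10}$$
The antiunitary map $F\mapsto F^*$ commutes with $B$ and fixes each $k_\zeta$. The boundary value of the resolvent from below is therefore the complex conjugate of (2.10).

We compute the jump at real $s$. Since $K^0$ is symmetric, so is $A$ with respect to the bilinear form $\int h_1h_2w_s\,d\omega$. Hence
$$\int V^0K_s(\cdot,\zeta)\,w_s\,d\omega=\int V_sK^0(\cdot,\zeta)\,w_s\,d\omega=V^0(\zeta)-V_s(\zeta),$$
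and (A3) gives $K_s(\cdot,\zeta)\simeq\frac i{2\pi}V_s(\zeta)e_-$. The function
$$K_s(\cdot,\zeta)-K_s(\cdot,\zeta)^*-\frac i{2\pi}V_s(\zeta)V_s^*$$
lies in $\mathcal N_s$ by (2.9) and has $c_-=0$. It vanishes by (U).

Because the boundary values are continuous, Stone's formula shows that the spectral measure $\Pi$ of $B$ is absolutely continuous on $(-1,1)$. Using (2.8) and $d(\tanh\pi s)=\pi\,ds/\cosh^2\pi s$, we find
$$\big(k_\omega,d\Pi\,k_\zeta\big)_\rho=\frac{V_s(\omega)\overline{V_s(\zeta)}}{4\pi\cosh\pi s}\,ds.\tag{2.11}$$

The $k_\zeta$ span a dense subspace, and $\Pi$ has no mass at $\pm1$. So $k_\zeta\mapsto\overline{V_s(\zeta)}$ extends to an isometry of $\mathcal X$ into $L^2\big(ds/(4\pi\cosh\pi s)\big)$, which turns bounded functions of $B$ into the same functions of $\tanh\pi s$. Its range is invariant under all bounded multiplications. The functions $s\mapsto V_s(\zeta)$ with rational $\zeta$ have no common zero, so the isometry is onto.

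An element $F\in\mathcal P$ equals $\int F(\zeta)k_\zeta\,\rho(\zeta)\,d\zeta$, so its image is $\int\bar V_sF\rho\,d\omega$. Since $V_s^*\in\mathcal N_s$,
$$\int\bar V_sF\,W(-\omega)\,d\omega=e^{-2\pi s}\int\bar V_sF\,W(\omega)\,d\omega.\tag{2.12}$$
To return to $\mathcal H$ we use $\|F\|^2=\frac12\big(F,(1+B)F\big)_\rho$. This gives $\|F\|^2=\int|\hat F|^2ds$, where
$$\hat F(s)=\frac{e^{-\pi s/2}}{\sqrt{2\pi}}\int\overline{V_s(\omega)}\,F(\omega)\,W(\omega)\,d\omega.\tag{2.13}$$
By (2.8) and (2.12), the map $F(\omega)\mapsto F^*(-\omega)$ becomes $\hat F(s)\mapsto e^{\pi s}\overline{\hat F(-s)}$, from which we read off $j$.

We have proved the following result.

> *In every partial wave, $F\mapsto\hat F$ extends to a unitary map from $\mathcal H$ onto $L^2(\mathbb R,ds)$, under which*
> $$\ln\delta=-2\pi s,\qquad(j\hat F)(s)=\overline{\hat F(-s)}.\tag{2.14}$$
> *In particular, the spectrum of $\ln\delta$ is $\mathbb R$, simple and purely absolutely continuous.*

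In position space we have $\hat F(s)=\int f\,\overline{\Phi_s}\,d\mathrm{vol}$, with the distributional solutions in $D$
$$\Phi_s=\frac{e^{-\pi s/2}}{\sqrt{2\pi}}\int V_s(\omega)\,U_\omega\,W(\omega)\,d\omega.\tag{2.15}$$
This establishes (1.2).

For real $f$, the relative entropy (1.1) of the coherent state $e^{i\phi(f)}\Omega$ equals $-(\phi(f)\Omega,\ln\delta\,\phi(f)\Omega)$ [23]. Since then $|\hat F(-s)|=e^{-\pi s}|\hat F(s)|$, we obtain
$$\mathcal S=2\pi\sum_Y\int_0^\infty s\,(1-e^{-2\pi s})\,\Big|\int f\,\Phi_s\,d\mathrm{vol}\Big|^2ds.\tag{2.16}$$

## 3 de Sitter spacetime

We first show that section 2 applies to de Sitter diamonds. The weight is now meromorphic, which allows us to replace (2.6) by a discrete system and to expand the modes in a series. We then give the Painlevé equations and treat large diamonds. The Hubble constant is set to $H=1$.

### 3.1 Geometry and free real scalar field

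Two timelike separated points lie on a geodesic, which an isometry moves to the center of the static patch
$$\frac{-dt^2+dr^2}{\cosh^2r}+\tanh^2r\,d\Omega_{d-2}^2.$$
Every diamond is thus isometric to $D=\{|t|+r<L\}$, where $2L$ is the proper time between its tips.

We consider $(\nabla^2-m^2)\phi=0$ with $m^2>0$, where any curvature coupling is included in $m^2$, and set
$$\mu=\sqrt{(d-1)^2/4-m^2}.$$
This number is real or imaginary, and the conformal field has $\mu=\frac12$. The Bunch–Davies vector $\Omega$ is cyclic and separating for $D$ [5]. In the static patch it is the quasifree thermal state at inverse temperature $2\pi$ [4].

The regular modes are $U_\omega=e^{-i\omega t}(\tanh r)^{1-d/2}\psi_\omega(r)Y$, where
$$-\partial_r^2\psi_\omega+\Big(\frac{\nu^2-\frac14}{\sinh^2r}-\frac{\mu^2-\frac14}{\cosh^2r}\Big)\psi_\omega=\omega^2\psi_\omega,$$
$$\psi_\omega=\frac{\sinh^ar\,\cosh^{\mu+1/2}r}{2^a\,\Gamma(\nu+1)}\;{}_2F_1\Big(\frac{\nu+1+\mu+i\omega}2,\frac{\nu+1+\mu-i\omega}2;\nu+1;-\sinh^2r\Big).$$
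Define
$$g(\omega)=\frac{2^{\nu-i\omega}}{\sqrt{2\pi}}\,\Gamma\Big(\frac{\nu+1+\mu-i\omega}2\Big)\Gamma\Big(\frac{\nu+1-\mu-i\omega}2\Big),\qquad W(\omega)=\frac{e^{\pi\omega}}{2\pi}\,g(\omega)g(-\omega).\tag{3.1}$$
Since $|\operatorname{Re}\mu|<\nu+1$, the function $g$ is analytic and non-zero for $\operatorname{Im}\omega\ge0$. It satisfies $g^*(\omega)=g(-\omega)$.

The map $f_i\mapsto\int_0^\infty\psi_\omega f_i\,dr$ is the Jacobi transform with parameters $(\nu,\mu)$. We use three of its properties [24], stated in our normalization.

1. It maps $\sinh^ar$ times the even elements of $C_c^\infty(-L,L)$ onto the even elements of $\mathcal P$.
2. It is inverted by integrating against $\psi_\omega$ with the measure $2\omega[W(\omega)-W(-\omega)]\,d\omega$ on $\omega>0$.
3. For bounded $r$ one has $|\psi_\omega(r)|\lesssim r^ae^{r|\operatorname{Im}\omega|}$.

The first property shows that $F$ again ranges over $\mathcal P$. The second, combined with the thermal factor $[2\omega(1-e^{-2\pi\omega})]^{-1}$, gives (2.1) with the weight (3.1). Stirling's formula gives (W1). Finally,
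$$v_s(\omega)=\frac1\pi\,g(\omega)g(-\omega)\sinh\pi(\omega-s)$$
satisfies (W2) with $\omega_s=s$. All results of section 2, in particular (2.14)–(2.16), therefore hold in de Sitter spacetime.

### 3.2 Modular data for the double cone

With $z=-i(\omega-s)$, the reflection formula for $\Gamma$ gives
$$iv_s=\gamma_+\gamma_-,\qquad\gamma_+=\frac{g(\omega)}{\Gamma(1+z)},\qquad\gamma_-=\frac{g(-\omega)}{\Gamma(-z)}.$$
The factor $\gamma_+$ is analytic in the closed upper half-plane and $\gamma_-$ in the closed lower one. There, up to asymptotic series $1+O(1/\omega)$,
$$\gamma_+\sim(-i\omega)^{a-1-is},\qquad\gamma_-\sim(i\omega)^{a+is}.$$
In the opposite half-planes, $1/\gamma_\pm$ have at most simple poles at integer $z$. By the reflection formula they are polynomially bounded away from these poles.

For $n\ge0$ put
$$\omega_n^+=s+in,\qquad\omega_n^-=-s+i(n+1),\qquad b_n^\pm=\frac{(-1)^{n+1}}{n!^2}\,e^{2i\omega_n^\pm L}\,\frac{g(\omega_n^\pm)}{g(-\omega_n^\pm)}.\tag{3.2}$$
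The same bounds give $|b_n^\pm|\lesssim\langle n\rangle^Ne^{-2nL}$. For constants $\epsilon^\pm$, consider the linear system for bounded sequences
$$x_n^\pm=\epsilon^\pm+\sum_{k\ge0}\frac{b_k^\mp x_k^\mp}{n+k+1}.\tag{3.3}$$
To a solution we associate
$$M_+=\epsilon^++\sum_k\frac{b_k^-x_k^-}{k+1+z},\qquad M_-=\epsilon^-+\sum_k\frac{b_k^+x_k^+}{k-z},\qquad h=\frac{e^{i\omega L}M_+}{\gamma_-}+\frac{e^{-i\omega L}M_-}{\gamma_+}.\tag{3.4}$$

The system says that $M_+=x_n^+$ at $z=n$ and $M_-=x_n^-$ at $z=-n-1$. With the choice (3.2), the residues of the two terms of $h$ then cancel at every integer $z$. By the maximum principle, $h\in\mathcal E$. Furthermore,
$$iv_sh=e^{i\omega L}\gamma_+M_++e^{-i\omega L}\gamma_-M_-.\tag{3.5}$$
Here $\gamma_+M_+$ is analytic and polynomially bounded in the upper half-plane, and $\gamma_-M_-$ in the lower one. Multiplying by $G\in\mathcal P$ and closing the contours shows that $h\in\mathcal N_s$. For $\epsilon^-=0$ we read off
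$$h\simeq\epsilon^+e_+-\Big(\sum_nb_n^+x_n^+\Big)e_-.\tag{3.6}$$

If $\epsilon^+=\epsilon^-=0$, then $h=0$ by (U). The two terms in (3.5) then continue each other, up to sign, to a polynomially bounded entire function. It decays along the imaginary axis and is therefore zero. Thus $M_\pm=0$ and $x_n^\pm=0$. The sums in (3.3) define a compact operator on $\ell^\infty$, so (3.3) has a unique solution for all real $s$ and $L>0$, and this solution is analytic in $(s,L)$.

From now on $x_n^\pm$ denotes the solution with $(\epsilon^+,\epsilon^-)=(1,0)$. By (3.6), it gives $h=V_s$ and $e^{i\vartheta}=-\sum_nb_n^+x_n^+$.

We can now evaluate (2.15). Multiply (3.5) by
$$\frac W{iv_s}=\frac{e^{\pi\omega}}{2i\sinh\pi(\omega-s)},$$
which has residue $e^{\pi s}/(2\pi i)$ at each point of $s+i\mathbb Z$. After smearing in $D$, the function $\omega\mapsto U_\omega$ belongs to $\mathcal P$. We indent the contour below $\omega=s$, and close it upwards for the first term and downwards for the second. This gives our main result.

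> *For every $d\ge3$, $m^2>0$ and $L>0$, the modular data of the de Sitter diamond are given by (1.2) and (2.14), with the modes*
> $$\Phi_s=\frac{e^{\pi s/2}}{\sqrt{2\pi}}\sum_{n\ge0}\Big(c_n^+\,U_{s+in}-c_n^-\,U_{s-i(n+1)}\Big),\qquad c_n^\pm=\frac{e^{i\omega_n^\pm L}\,g(\omega_n^\pm)}{n!}\,x_n^\pm.\tag{3.7}$$

The $n$-th term is bounded by a power of $n$ times $e^{-n(L-|t|-r)}$. The series therefore converges locally uniformly in the whole diamond.

### 3.3 Painlevé equations

The dependence on $L$ closes into ordinary differential equations. Let a prime denote $\partial_L$, and abbreviate $\mathsf S=\sinh2L$, $\mathsf C=\cosh2L$ and $P(\eta)=(\eta+\nu)^2-\mu^2$. Define
$$p=\frac{\vartheta'}2-2s\coth2L,\qquad e^{i\chi}=\frac{V_s(i-p)}{V_s(-i-p)}.\tag{3.8}$$
By (2.8) and the absence of non-real zeros, $p$ and $\chi$ are real and regular for all $L>0$. Appendix B shows that
$$\begin{aligned}\mathsf S\,p'&=2(\nu^2-\mu^2-p^2)\sin\chi+4\nu p\cos\chi,\\ \mathsf S\,\chi'&=4s\,\mathsf S+4p\,(\mathsf C-\cos\chi)-4\nu\sin\chi,\end{aligned}\tag{3.9}$$
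and that as $L\to\infty$
$$p\to-s,\qquad e^{i\chi}\to\frac{g(s)\,g(i-s)}{g(-s)\,g(i+s)}.\tag{3.10}$$
These limits fix the solution. Indeed, the equations have the form $p'=O(e^{-2L})$ and $\chi'=4(p+s)+O(e^{-2L})$, so integrating from infinity gives a contraction for large $L$.

In the variables $\xi=e^{-4L}$, $y=e^{i\chi-2L}$ and $\varpi=(\mu+\nu-ip)/(2y)$, the system (3.9) becomes $dy/d\xi=\partial_\varpi\mathsf H$, $d\varpi/d\xi=-\partial_y\mathsf H$, where
$$\begin{aligned}\xi(\xi-1)\mathsf H={}&y(y-1)(y-\xi)\varpi^2+\nu(\nu+\mu)(y-\xi)\\&-\big[\mu(y-1)(y-\xi)+(a-is)\,y(y-\xi)+(a-1+is)\,y(y-1)\big]\varpi.\end{aligned}$$
This is Okamoto's Hamiltonian [26]. Thus $y(\xi)$ solves **Painlevé VI** [25, Eq. 32.2.6] with parameters
$$(\alpha,\beta,\gamma,\delta)=\tfrac12\big(\mu^2,\ -\mu^2,\ (a-is)^2,\ 1-(a+is)^2\big).\tag{3.11}$$

This solution determines the eigenfunctions as well as their phase. As shown in appendix B, the real function $E=e^{-i\vartheta/2}V_s(\omega)$ satisfies
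$$E''+\big[(\omega-\vartheta'/2)^2-\Lambda\big]E=0,\tag{3.12}$$
$$\mathsf S^2\Lambda=2\,\mathsf C\operatorname{Re}\big[e^{i\chi}P(ip)\big]+2(p^2+\nu^2+\mu^2)+4s^2-1.\tag{3.13}$$
As $L\to0$ we have $V_s/V^0\to1$ (appendix A), so
$$E\sim\pm(2L)^a\,\frac{|\Gamma(a+is)|}{\Gamma(2a)}.$$
This singles out $E$ up to sign, since the second solution $E\int E^{-2}dL$ dominates it for $2a\ge1$.

For the conformal field, $g(\omega)=\Gamma(a-i\omega)$. Substitution shows that (3.9) and (3.10) then have the elementary solution
$$p=-s\tanh L,\qquad e^{i\chi}=\frac{a-ip}{a+ip}.$$

The corresponding equations for the Minkowski eigenfunctions (2.6) follow from the limit $H\to0$, which is justified in appendix C. With $p=\vartheta'/2-s/L$ and $\kappa=2(\partial_\omega V_s/V_s)(-p)$, they read
$$Lp'=(m^2-p^2)\kappa+2\nu p,\qquad L\kappa'=4sL+p\,(4L^2+\kappa^2)-2\nu\kappa.\tag{3.14}$$
Equation (3.12) holds with
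$$4L^2\Lambda=(m^2-p^2)(4L^2-\kappa^2)-4\nu p\kappa+4(s^2+\nu^2)-1.\tag{3.15}$$
Both statements apply away from the poles of $\kappa$, which are isolated. Eliminating $\kappa$ where $p^2\ne m^2$, we find that $(p+m)/(p-m)$ solves **Painlevé V** [25, Eq. 32.2.5] in the variable $mL$, with parameters
$$(\alpha,\beta,\gamma,\delta)=\big(\nu^2/2,\ -\nu^2/2,\ 8s,\ 8\big).$$
Initial data at any $L$ are supplied by (2.6) and (2.7).

### 3.4 Large diamonds

Keep the past tip at $t=t_0$ and let $L\to\infty$. The diamonds exhaust the region $t-r>t_0$, which is the one studied in static coordinates in [7].

Moving the center to $t_0+L$ multiplies $U_\omega$ by $e^{i\omega(t_0+L)}$. From (3.3) we have, uniformly in $n$,
$$x_n^+=1+O(e^{-2L}),\qquad x_n^-=\frac{b_0^+}{n+1}+O(e^{-2L}),\qquad|b_0^+|=1.\tag{3.16}$$
After removing the phase $-b_0^+e^{ist_0}$, the modes (3.7) therefore converge, locally uniformly in $s$ and in the region, to
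$$\Phi_s^\infty=\frac{e^{\pi s/2}}{\sqrt{2\pi}}\sum_{n\ge0}\frac{e^{nt_0}\,g(in-s)}{n!}\,U_{s-in}.\tag{3.17}$$
The operators $B$ are the compressions of multiplication by $\tanh\pi\omega$ to an increasing family of subspaces of $L^2(\rho\,d\omega)$. They converge strongly to the operator $B$ of the limiting region, so their spectral measures converge weakly. The limit has no mass at $\pm1$. Hence (1.2) holds for this region with the fully explicit modes (3.17).

For $\mu=\frac12$, the coefficient of $r^\ell Y$ in (3.17) as $r\to0$ is a binomial series. It sums to a multiple of
$$e^{-ist}\,(1-e^{t_0-t})^{-a-is},$$
an eigenfunction of $\partial_t-e^{t_0-t}(\partial_t-a)$ with eigenvalue $-is$. Up to the factor $2\pi$ and the orientation of the flow parameter, this operator is the generator found in [7], evaluated at the center.

For any mass, only $n=0$ survives in (3.17) as $t_0\to-\infty$. We recover $\ln\delta=-2\pi\omega$ for the static patch.

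## 4 Conclusions

We have obtained the spectral decomposition of the modular operator, together with the modular conjugation, for massive free scalar fields in de Sitter and Minkowski diamonds with $d\ge3$. No expansion in the mass or in the size of the diamond is involved. The eigenfunctions are specified by uniquely solvable linear equations, (2.6) and (3.3), and are governed by Painlevé transcendents. The conformal case corresponds to an elementary solution of Painlevé VI.

The method is restricted to free fields, and we have not treated interacting conformal theories or light cones. Formula (2.16) allows the entropy inequalities studied in [8] for conformal fields to be examined at any mass. The singularities of the modular Hamiltonian as a kernel on a Cauchy surface require the large-$s$ behavior of (3.9) and (3.14), which we have not determined.

## A The massless kernel

Let $\mathsf U$ be Tricomi's function. For real $\omega\ne0$, the connection formula [25, Eq. 13.2.41] gives
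$$\begin{aligned}(i\omega)^b(-i\omega)^{2\nu-b}\,\mathcal F_b(\omega)=(2L)^b\Big[&e^{i\omega L}(-i\omega)^{2\nu}\,\mathsf U(b,2a,-2i\omega L)\\&-\frac{\Gamma(2a-b)}{\Gamma(b)}\,e^{-i\omega L}(i\omega)^{2\nu}\,\mathsf U(2a-b,2a,2i\omega L)\Big].\end{aligned}\tag{A.1}$$
Since $iv_s^0=(i\omega)^{a+is}(-i\omega)^{a-1-is}$, we obtain splittings
$$iv_s^0V^0=h_++h_-,\qquad iv_s^0\tilde V^0=\tilde h_++\tilde h_-.$$
Here $e^{\mp i\omega L}h_\pm$ and $e^{\mp i\omega L}\tilde h_\pm$ are analytic in the upper or lower half-plane respectively. They are polynomially bounded at infinity and at most logarithmic at $0$. Closing contours proves the first two statements of (A1).

The expansion $\mathsf U(b,c,Z)\sim Z^{-b}(1+O(1/Z))$ gives the asymptotics of all these functions. For real $s$ it yields $V^0\simeq e_++c^0e_-$ and $\tilde V^0\simeq(-i\omega+\text{const})\,e_-$. The first two statements of (A3) follow.

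For $\operatorname{Im}\zeta>0$, closing contours also gives
$$\int GK^0(\cdot,\zeta)\,v_s^0\,d\omega=G(\zeta)\,\big(h_+\tilde V^0-\tilde h_+V^0\big)(\zeta).$$
On the real axis the last factor equals $\tilde h_-V^0-h_-\tilde V^0$. It therefore extends to a polynomially bounded entire function, the singularity at $0$ being removable. It tends to $1$ along the real axis, so it equals $1$. By continuity in $\zeta$, this completes (A1).

Let $\sigma=\operatorname{Im}s\in[0,\frac14]$. On the real axis, $|V^0|\lesssim\langle\omega\rangle^{\sigma-a}$ and $|\tilde V^0|\lesssim\langle\omega\rangle^{1-a-\sigma}$, and the same bounds hold for their derivatives. By (W1), for $h$ in the unit ball of $\mathcal B$,
$$|K^0(\omega,\zeta)h(\zeta)w_s(\zeta)|\lesssim\frac{\langle\omega\rangle^{\sigma-a}\langle\zeta\rangle^{-1-\sigma}+\langle\omega\rangle^{1-a-\sigma}\langle\zeta\rangle^{\sigma-2}}{\langle\omega-\zeta\rangle}.\tag{A.2}$$
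Integration over $\zeta$ gives $Ah=O(|\omega|^{-a-\sigma})$.

Since $\langle\zeta\rangle\lesssim\langle\omega\rangle\langle\omega-\zeta\rangle$, the $\mathcal B$-norm of (A.2) is $O(\langle\zeta\rangle^{\sigma-2})$. So $A$ is a norm-convergent integral of rank-one operators with range in the closed subspace $\mathcal B\cap\mathcal E$. It is therefore compact, and continuous in $(s,L)$ by dominated convergence. This proves (A2).

For the last statement of (A3), take $\sigma=0$. By (A.2), the region $|\zeta|>|\omega|/2$ contributes $O(|\omega|^{-a-1}\ln|\omega|)$ to $Ah$. So does the term $V^0(\omega)\tilde V^0(\zeta)$ in the region $|\zeta|<|\omega|/2$. In the remaining term we replace $1/(\omega-\zeta)$ by $1/\omega$ and extend the integral to $\mathbb R$, with an error of the same order. What is left is
$$-\frac{\tilde V^0(\omega)}{2\pi\omega}\int V^0hw_s\,d\zeta,$$
as claimed.

Dominated convergence also gives **stability**. If weights converge almost everywhere and satisfy (W1) with a common constant, their operators $A$ converge in norm, locally uniformly in $L$. If the limit satisfies (W2), then $V_s$, $(1+A)^{-1}\tilde V^0$ and $e^{i\vartheta}$ converge. By the Phragmén–Lindelöf principle, the convergence is locally uniform in complex $\omega$.

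Scaling maps size $L$ and weight $W$ to size $1$ and weight $L^{2\nu}W(\omega/L)$. As $L\to0$ these weights converge in the above sense to the massless one. Hence $V_s(\omega)/V^0(\omega)\to1$ at fixed $\omega$.

## B The Lax pair

Let $M$ be the matrix whose columns are $(M_+,M_-)^T$ from (3.4), for $(\epsilon^+,\epsilon^-)=(1,0)$ and $(0,1)$. On the circles $|z|=n+\frac12$ we have $M=1+M^{(1)}/z+O(z^{-2})$. Put
$$\Psi=\operatorname{diag}\big(e^{i\omega L}/\gamma_-,\ e^{-i\omega L}/\gamma_+\big)\,M.$$
The sum of its rows is an entire row vector $(V,\tilde V)$, with $V=V_s$. We assume $s\ne\pm\operatorname{Im}\mu$, so that $g(\omega)g(-\omega)$ has no pole at integer $z$. The final equations extend to the excluded values by continuity.

Since $\Psi$ has at most simple poles, located at integer $z$,
$$\Psi=\begin{pmatrix}1/\sin\pi z&0\\-1/\sin\pi z&1\end{pmatrix}N$$
with $N$ entire. Then $\det M=-g(\omega)g(-\omega)\det N/\pi$ is regular at integer $z$. By Liouville's theorem $\det M=1$, and so $N$ is invertible at those points.

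Set $\eta=-i\omega$. The functional equation of $\Gamma$ gives $g(\omega+i)=P(\eta)g(\omega-i)$, and hence
$$\begin{aligned}R&:=P(\eta)\,\Psi(\omega-i)^{-1}\Psi(\omega+i)\\&=M(z-1)^{-1}\operatorname{diag}\Big(e^{-2L}\frac{P(\eta)P(-\eta)}{z(z+1)},\ e^{2L}z(z+1)\Big)M(z+1).\end{aligned}$$
Written in terms of $M$, the matrices $R$ and $\Psi^{-1}\Psi'$ can have poles only at integer $z$. Written in terms of $N$, they are regular there. They are thus polynomials, fixed by their expansion at infinity. We find
$$\Psi'=\Psi\begin{pmatrix}-\eta&\tilde q\\q&\eta\end{pmatrix},\qquad q=2M^{(1)}_{21}=2e^{i\vartheta},\qquad\tilde q=-2M^{(1)}_{12},\tag{B.1}$$
$$R=\begin{pmatrix}e^{-2L}\big[\eta^2-(1+2is)\eta+r_1\big]&\tilde q\,\mathsf S\,\eta+r_3\\ q\,\mathsf S\,(\eta-\eta_0)&e^{2L}\big[\eta^2+(1+2is)\eta+r_2\big]\end{pmatrix},\tag{B.2}$$
with $r_i$ and $\eta_0$ independent of $\eta$. Moreover, $\det R=P(\eta)P(-\eta)$.

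Differentiating the definition of $R$ with (B.1) gives
$$R_{11}'=-2R_{11}+qR_{12}-\tilde qR_{21},\qquad R_{21}'=-2\eta R_{21}-q\,(R_{11}-R_{22}).\tag{B.3}$$
The coefficient of $\eta$ in the second equation reads
$$(q\mathsf S)'=2q\mathsf S\eta_0+2(1+2is)\mathsf Cq.$$
Thus $\eta_0=ip$, with $p$ as in (3.8).

The definition of $R$ also implies
$$P(\eta)V(\omega+i)=R_{11}V(\omega-i)+R_{21}\tilde V(\omega-i).$$
Evaluate this and $\det R$ at $\eta_0$, where $R_{21}=0$. With $u=e^{i\chi}$ we obtain
$$R_{11}(\eta_0)=uP(\eta_0),\qquad R_{22}(\eta_0)=P(-\eta_0)/u.\tag{B.4}$$
Here and below we may divide by $P(ip)$. It is analytic in $(s,L)$ and not identically zero, since $p\to-s$ by (3.16), and the resulting identities extend by continuity.

At $\eta=\eta_0$, the second equation of (B.3) gives
$$\mathsf S\,\eta_0'=uP(\eta_0)-P(-\eta_0)/u,\tag{B.5}$$
which is the first equation of (3.9).

Differentiating $\det R$ with respect to $\eta$ at $\eta_0$ yields
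$$q\mathsf SR_{12}=R_{22}\,\partial_\eta R_{11}+R_{11}\,\partial_\eta R_{22}-\partial_\eta[P(\eta)P(-\eta)].$$
Together with (B.3) and (B.5), this gives
$$\mathsf S\,\frac{d}{dL}R_{11}(\eta_0)=R_{11}\,\big(\partial_\eta\operatorname{tr}R-2\mathsf S\big)-\partial_\eta[P(\eta)P(-\eta)]\,\Big|_{\eta_0}.$$
We insert (B.4) and $\partial_\eta\operatorname{tr}R=4\mathsf C\eta+2(1+2is)\mathsf S$, and use (B.5) once more. The result is
$$\mathsf S\,\frac{u'}u=4is\,\mathsf S+4\mathsf C\eta_0-2u(\eta_0+\nu)-\frac2u(\eta_0-\nu),$$
which is the second equation of (3.9).

For the boundary values, (3.16) gives $e^{i\vartheta}=e^{2isL}g(s)/g(-s)+O(e^{-2L})$. This expansion may be differentiated, so $p=-s+O(e^{-2L})$. The leading terms of (3.4) near $\omega=s\pm i$ are
$$V(i-p)\sim-\frac{b_0^+\,e^{L-isL}}{g(i+s)},\qquad V(-i-p)\sim\frac{e^{L+isL}}{g(i-s)}.$$
Their ratio gives (3.10).

Finally, eliminating $\tilde V$ from (B.1) gives
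$$E''+\big[(\omega-\vartheta'/2)^2+i\vartheta''/2-q\tilde q\big]E=0.$$
Since $E$ is real for real $\omega$, this is (3.12) with $\Lambda=\operatorname{Re}(q\tilde q)$. The coefficient of $\eta^2$ in $\det R$ gives
$$q\tilde q\,\mathsf S^2=r_1+r_2-(1+2is)^2+2(\nu^2+\mu^2),$$
and (B.4) gives
$$r_1+r_2=e^{2L}uP(ip)+e^{-2L}P(-ip)/u+2p^2.$$
Taking the real part proves (3.13).

## C The flat limit

Restoring $H$ replaces $L$, $m$, $\omega$ and $p$ by $HL$, $m/H$, $\omega/H$ and $p/H$. The weight becomes $W_H(\omega)=H^{2\nu}W(\omega/H)$. For small $H$ the parameter $\mu$ is imaginary, $m_H=H|\mu|\to m$, and
$$W_H(\omega)=n_H(\omega+m_H)\,n_H(\omega-m_H),\qquad n_H(x)=\frac{(2H)^\nu}{2\pi}\,e^{\pi x/(2H)}\,\Big|\Gamma\Big(\frac{\nu+1+ix/H}2\Big)\Big|^2.$$
By Stirling's formula, $n_H(x)\to\Theta(x)x^\nu$ for $x\ne0$. The functions $n_H$ are uniformly bounded on compact sets, and the error is $O(H^2|x|^{\nu-2})$ for $|x|\ge1$. So $W_H$ converges almost everywhere to the Minkowski weight and satisfies (W1) uniformly.

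The function $\tilde V$ of appendix B lies in $\mathcal N_s$ and satisfies $\tilde V\simeq(-i\omega+\text{const})\,e_-$. By (U), it equals $(1+A)^{-1}\tilde V^0$. Stability then shows that $V$, $\tilde V$ and $e^{i\vartheta}$ converge to their Minkowski counterparts.

Since $e^{-i\vartheta/2}V$ is real, (B.1) at $\omega=0$ gives
$$\vartheta'=4\operatorname{Im}\big[e^{i\vartheta}\tilde V(0)/V(0)\big].$$
The limit of $V(0)$ is non-zero by (2.8). Hence $\vartheta'$ and $p=\vartheta'/2-2sH\coth2HL$ converge locally uniformly in $L$.

Next consider
$$\kappa_H=\frac2H\tan\frac\chi2=\frac{2\operatorname{Im}E(iH-p)}{H\operatorname{Re}E(iH-p)}.$$
The zeros of the limiting function $E$ are simple, so $\kappa_H$ converges locally uniformly to $\kappa$ as a point of the projective line. In terms of $\kappa_H$, the second equation of (3.9) is the Riccati equation
$$\frac{\mathsf S}H\,\kappa_H'=\Big[\frac{4s\mathsf S}H+\frac{4p(\mathsf C-1)}{H^2}\Big]\Big(1+\frac{H^2\kappa_H^2}4\Big)+2p\kappa_H^2-4\nu\kappa_H,$$
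where now $\mathsf S=\sinh2HL$ and $\mathsf C=\cosh2HL$.

Its integrated form, in the coordinate $\kappa_H$ or $1/\kappa_H$, passes to the limit and gives the second equation of (3.14). At a pole of $\kappa$ this reads $L(1/\kappa)'=-p$. There $V(-p)=0\ne V(0)$, so $p\ne0$ and the pole is isolated. Away from the poles, the integrated forms of the first equation of (3.9) and of (3.12) also converge. Their limits are the first equation of (3.14), and (3.12) with the potential (3.15).
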